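\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fthm}{Theorem}
\renewcommand{\thefthm}{\Alph{fthm}}
\newtheorem{fcor}[fthm]{Corollary}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\g}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fz}{\mathfrak z}
\newcommand{\gm}{\mathfrak m}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Higgs}{\mathrm{Higgs}}
\newcommand{\HC}{\mathrm{HC}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Fr}{\mathsf{Fr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}}
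\newcommand{\tX}{\widetilde X}

\title{Frobenius splitting at the critical level\\ and multiplicity one for opers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be the moduli space of regularly stable $G$-bundles on a curve of genus $g$ in characteristic $p$. The Frobenius direct image of $\omega_M^{(1-p)/2}$ decomposes into blocks indexed by opers of the dual group with nilpotent $p$-curvature. If the $p$-curvature is regular everywhere, we show that the block is a trivial bundle whose sections form a free module of rank one over the local ring of the scheme of nilpotent opers. This holds for $\SL_2$ when $p\ge3$ and $g\ge4$, and for every simply connected simple group when $p$ and $g/p$ are large. Each such oper therefore has a unique eigenfunction among generalized theta functions. Its product with the eigenfunction of the dual oper splits $M$ exactly when the oper is ordinary in Mochizuki's sense. The main step splits the Azumaya algebra of differential operators along singular Hitchin fibers, including the nilpotent cone.
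\end{abstract}

\section*{Introduction}

The Frobenius splittings of a flag manifold are governed by one representation. By Andersen \cite{And80} and Haboush \cite{Hab80}, the Frobenius direct image of $\omega^{(1-p)/2}$ is the trivial bundle whose fiber is the Steinberg module, and two Steinberg vectors that pair to $1$ multiply to a splitting \cite[\S2.3]{BK05}. Kato \cite{Kat21} extended Frobenius splitting to the semi-infinite flag manifold, a space that goes back to the wish of Lusztig and Feigin--Frenkel to connect modular representation theory with affine Lie algebras at the critical level. He obtains his splitting from the thick flag manifold, which parametrizes bundles on $\mathbb P^1$ with level structure, and he singles it out by its behavior under Iwahori subgroups.

On a curve of higher genus there is no such symmetry to single out a splitting. On the other hand, the canonical bundle is available, and its $\frac{1-p}{2}$-th power lies at the critical level modulo $p$. The aim of this paper is to show that, in this setting, the role of the Steinberg module is played by a ring of functions on Langlands parameters.

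\medskip

We need some notation to state the results. Let $k$ be an algebraically closed field of characteristic $p$, let $G$ be a simply connected simple group over $k$ with dual group $\check G$, and let $C$ be a smooth projective connected curve of genus $g$. Throughout, $p\ge p_0(G)$ and $g\ge g_0(G)$ for constants that depend only on the root system. For $G=\SL_2$ we take $p_0=3$ and $g_0=4$. Let $M$ be the moduli space of regularly stable $G$-bundles on $C$, a smooth variety of dimension $N=(g-1)\dim G$. We set
$$L:=\omega_M^{(1-p)/2},\qquad \cE:=\Fr_*L,$$
where $\Fr:M\to M^{(1)}$ is the relative Frobenius morphism. Let $\cD$ be the sheaf of crystalline differential operators on $L$.

Let $\Op$ be the space of $\check G$-opers on $C$, and let $h:T^*M\to\cB$ be the Hitchin map. The characteristic polynomial of the $p$-curvature defines a finite flat map $V:\Op\to\cB^{(1)}$. The finite scheme $\cN:=V^{-1}(0)$ is the scheme of \emph{nilpotent} opers. We write $A_\chi$ for its local ring at $\chi$. An oper is \emph{regular} if its $p$-curvature is a regular element at every point of $C$. Following Mochizuki \cite{Moc96}, we call $\chi\in\cN$ \emph{admissible} if it is regular, and \emph{ordinary} if $A_\chi=k$. The diagram automorphism $-w_0$ induces an involution $\chi\mapsto\chi^*$ of $\Op$.

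\begin{fthm}[$\doteq$ Theorem \ref{decomp}]\label{A}
The quantum Hitchin Hamiltonians define an action of $\cO(\cN)$ on $\cE$. In the resulting decomposition $\cE=\bigoplus_{\chi\in\cN}\cE_\chi$, we have $\operatorname{rank}\cE_\chi=\dim_kA_\chi$ and $\cE_\chi^\vee\cong\cE_{\chi^*}$.
\end{fthm}

Our main result determines the admissible blocks. It involves one more constant $c(G)$, which again depends only on the root system.

\begin{fthm}[$\doteq$ Theorem \ref{main}]\label{B}
Let $\chi\in\cN$. Assume one of the following:
\begin{enumerate}
\item $\chi$ is ordinary;
\item $\chi$ is admissible and $G=\SL_2$;
\item $\chi$ is admissible and $g\ge c(G)\,p$.
\end{enumerate}
Then $\cE_\chi\cong A_\chi\otimes\cO_{M^{(1)}}$ as a module over $A_\chi\otimes\cO_{M^{(1)}}$.
\end{fthm}

\begin{fcor}[$\doteq$ Corollary \ref{eigen}]\label{C}
In the setting of Theorem \ref{B}, we have:
\begin{enumerate}
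\item The generalized $\chi$-eigenspace of $H^0(M,L)$ is free of rank one over $A_\chi$. It contains a unique eigenfunction $s_\chi$ up to scalar;
\item The variety $M$ is Frobenius split;
\item A multiple of $s_\chi s_{\chi^*}\in H^0(M,\omega_M^{1-p})$ splits $M$ if and only if $\chi$ is ordinary.
\end{enumerate}
\end{fcor}

For $G=\SL_2$, the ordinary opers are the objects from which Mochizuki builds canonical $p$-adic liftings of $C$. Corollary \ref{C} attaches to each of them a canonical Frobenius splitting of $M$, which is the square of a theta function. For any $G$, admissible opers exist on a general curve (Corollary \ref{exist}).

Corollary \ref{C} is a characteristic $p$ counterpart of the analytic Langlands correspondence of Etingof--Frenkel--Kazhdan \cite{EFK}. Sections of $L$ replace half-densities, the Cartier trace replaces integration, and admissible opers replace real opers. Frobenius splittings of moduli spaces of vector bundles on a general curve were constructed by Mehta--Ramadas \cite{MR96} and Sun--Zhou \cite{SZ}, by methods that do not involve opers.

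Case 3) of Theorem \ref{B} follows from a statement about all Hitchin fibers. Recall that $\cD$ is an Azumaya algebra on $T^*M^{(1)}$, and that Beilinson--Drinfeld \cite{BD} attach to an oper $\chi$ the module $\cD/\cD\gm_\chi$.

\begin{fthm}[$\doteq$ Theorem \ref{split}]\label{D}
Assume $g\ge c(G)\,p$, and let $\chi\in\Op$ be regular. Then $\cD/\cD\gm_\chi$ is a vector bundle of rank $p^N$ on the scheme-theoretic fiber of $T^*M^{(1)}\to\cB^{(1)}$ over $V(\chi)$. Hence it splits the Azumaya algebra $\cD$ on this fiber.
\end{fthm}

Splittings of this kind are the basis of the geometric Langlands correspondence in characteristic $p$. They were constructed by Bezrukavnikov--Braverman \cite{BB07} and Chen--Zhu \cite{CZ17} over smooth spectral or cameral curves, and by Groechenig \cite{Gro16} over integral spectral curves for $\mathrm{GL}_n$. Theorem \ref{D} places no condition on the cameral curve.

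The work closest to ours is that of Bezrukavnikov--Travkin \cite{BT}. They quantize the Hitchin system of $\mathrm{GL}_n$ in characteristic $p$, and they combine a rank count with the Cohen--Macaulay property over the locus of smooth spectral curves. We use the same combination. The appendix to \cite{BT} proves that $V$ is finite and flat. It also discusses the resulting spectrum on half-forms and its parallel with \cite{EFK}. Theorem \ref{A} is a modest step beyond these ideas.

The difficulty in Theorem \ref{B} is that $L$ has zero $p$-curvature. It therefore lives on the zero section of $T^*M^{(1)}$, where the differential of $h$ vanishes and abelianization is not available. We view $\cD$ as a Cohen--Macaulay sheaf on $\Op\times_{\cB^{(1)}}T^*M^{(1)}$. This scheme is singular at the points we need unless $\chi$ is ordinary. We show that, near regular opers, the differential of $V$ supplies the directions missed by that of $h$ outside codimension four. Grothendieck's theorem on factorial complete intersections then forces $\cD$ to be locally free. For $\SL_2$ we vary the curve instead, and argue as in Diamond's proof of multiplicity one \cite{Dia97}.

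We do not describe the non-admissible blocks beyond Theorem \ref{A}. We do not know whether the hypothesis $g\ge c(G)p$ can be removed for $G\ne\SL_2$, and we have not computed $p_0(G)$ in general.

\medskip

Section one gathers the facts on bundles, opers and differential operators that we use. Section two compares the center at the critical level with the $p$-center and proves Theorem \ref{A}. Section three proves Theorem \ref{D} and treats $\SL_2$. Section four deduces Theorem \ref{B} and Corollary \ref{C}.

\section{Preliminaries}

\subsection{Groups and invariants}\label{groups}

Let $\g=\operatorname{Lie}G$, with Cartan subalgebra $\ft$, Weyl group $W$, rank $r$ and set of positive roots $\Delta_+$. We identify $\g^*/\!/G=\ft^*/W=\check\g/\!/\check G$. We fix homogeneous generators $Q_1,\dots,Q_r$ of the invariants, defined over $\mathbb F_p$, of degrees $d_i\ge2$. Let $e,f\in\check\g$ belong to a principal $\mathfrak{sl}_2$-triple.

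We take $p_0(G)$ so large that $p\nmid|W|$, that Theorem \ref{FF} below applies, and that the following standard statements hold.
\begin{itemize}
\item We have $\check\g=[f,\check\g]\oplus\check\g^e$.
\item The differential of $Q=(Q_1,\dots,Q_r)$ is surjective exactly at the regular elements, where its kernel is tangent to the orbit. The non-regular elements have codimension three.
\item The adjoint bundle of a semistable $G$-bundle is semistable. So are the graded pieces of the adjoint bundle of any $G$-bundle with respect to its canonical reduction \cite{IMP}.
\end{itemize}
We set $\fc:=\bigoplus_i\omega_C^{d_i}$, so that $\cB=H^0(C,\fc)$ has dimension $N$.

\subsection{Moduli spaces of $G$-bundles}

Let $\Bun$ be the stack of $G$-bundles on $C$. A stable bundle is \emph{regularly stable} if its automorphism group scheme is the center of $G$. These bundles form an open substack, which is a gerbe over $M$ \cite{BH12}.

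\begin{lem}\label{codim}
For each $\ell\ge0$ there is a constant $a=a(G,\ell)$, independent of $p$ and $C$, with the following property. Outside a closed substack of $\Bun$ of codimension $\ge g-a$, every bundle $P$ is regularly stable and satisfies $H^0(C,\ad P(D))=0$ for all effective divisors $D$ of degree $\ell$.
\end{lem}

\begin{proof}
We may assume $g>\ell$. The non-stable bundles have codimension $\ge g-1$ \cite[Lemma 2.1]{BH12}. Let $U$ be a smooth chart of the semistable locus. Let $Y$ be the scheme of triples $(P,D,\sigma)$ with $P\in U$, $\deg D=\ell$ and $0\ne\sigma\in H^0(\ad P(D))$.

Put $b=(\ell+1)\dim G$. At a point of $Y$, let $\mathcal J\neq0$ be the image of $[\sigma,-]:\ad P\to\ad P(D)$ and let $\mathcal Q$ be its cokernel. Semistability gives $0\le\deg\mathcal J\le\ell\operatorname{rank}\mathcal J$, and hence $h^1(\mathcal J)\ge g-1-\ell$. It also gives $h^0(\ad P(D))\le b$ and $h^0(\mathcal Q)\le b$, since $h^0\le\deg+\operatorname{rank}$ for a sheaf whose quotients all have non-negative degree. Therefore the map
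$$[\sigma,-]:H^1(\ad P)\longrightarrow H^1(\ad P(D))$$
has rank at least $g-1-\ell-b$. A tangent vector of $Y$ that keeps $D$ fixed deforms $P$ within the kernel of this map. Thus $\dim Y\le\dim U-(g-1-\ell-b)+\ell+b$.

It remains to consider stable $P$ with $H^0(\ad P)=0$. The automorphism group of $P$ is finite and reduced. It has no element of order $p$, as Springer's isomorphism would turn one into a section of $\ad P$. Hence a non-central automorphism reduces $P$ to the centralizer $H$ of a non-central semisimple element. There are finitely many such $H$ up to conjugacy, and the stack of $H$-bundles has dimension $(g-1)\dim H\le N-(g-1)$.
\end{proof}

\begin{prop}\label{geom}
For $g\ge g_0(G)$, we have:
\begin{enumerate}
\item $H^0(M,\cO)=k$, $H^1(M,\cO)=0$, and $\Pic M\cong\mathbb Z$ with $\omega_M$ non-trivial;
\item The generic fiber of $h$ is geometrically integral, and $h^*:\cO(\cB)\to\Gamma(T^*M,\cO)$ is an isomorphism.
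\end{enumerate}
\end{prop}

\begin{proof}
For $\Bun$ in place of $M$, the first assertion holds because $\Gamma(\Bun,\cO)=k$ and the Picard functor is the constant group $\mathbb Z$ \cite{Fal03,BH10}. It passes to $M$ since the center has order prime to $p$ and the complement of the regularly stable locus has codimension $\ge3$. The last fact is Lemma \ref{codim}. For $\SL_2$ this complement is the non-stable locus, of codimension $g-1$.

Let $Z\subset\Bun$ be a locally closed substack that avoids the regularly stable locus and on which $h^0(\ad P)=n$. We claim that $\operatorname{codim}Z\ge n+2$. If $Z$ consists of semistable bundles, then $n\le\dim G$ and Lemma \ref{codim} applies. Otherwise we may assume that $Z$ lies in a Harder--Narasimhan stratum, whose parabolic has nilradical $\mathfrak u\neq0$. Then
$$\operatorname{codim}Z\ge(g-1)\dim\mathfrak u+\deg\mathfrak u_P,\qquad n\le\dim G+\deg\mathfrak u_P,$$
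and the claim follows for large $g$.

For $\SL_2$ we check it for $g\ge4$. A destabilizing line bundle of degree $d>0$ gives codimension $\ge g-1+2d$ and $n\le2d+1$. A semistable bundle with $n>0$ is decomposable or is a self-extension of a $2$-torsion line bundle, which gives codimension $\ge2g-2$ and $n\le3$. If $n=0$, the codimension is at least $g-1$.

The Higgs bundles over $Z$ form a stack of dimension $\dim Z+N+n\le2N-2$. Let $\Higgs^{\rm reg}$ be the stack of everywhere regular Higgs bundles. It is smooth over $\cB$ of relative dimension $N$ and has the Kostant section. Over a dense open subset of $\cB$ it contains all Higgs bundles, and its fibers there are gerbes over abelian varieties (\cite[\S4]{Ngo10}, \cite[\S2]{CZ17}). Thus the generic fiber of $h$ is a non-empty open subset of an abelian variety. A function on $T^*M$ extends to $\Higgs^{\rm reg}$ by the codimension estimate. It is constant on general fibers, so it is the pullback of its restriction to the Kostant section.
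\end{proof}

\subsection{Opers and their $p$-curvatures}

In a local coordinate $z$, an oper has a unique form $\nabla=\partial_z+f+v(z)$ with $v\in\check\g^e[\![z]\!]$. The space $\Op$ is an affine space modeled on $\cB$, and $A:=\cO(\Op)$ is filtered with $\operatorname{gr}A=\cO(\cB)$ \cite[\S3]{BD}. The $p$-curvature $\psi=\nabla^p$ is a horizontal section of the adjoint bundle. Hence $Q_i(\psi)\in k[\![z^p]\!]$, and these series define $V:\Op\to\cB^{(1)}$.

\begin{thm}[Bezrukavnikov--Chen--Zhu, appendix to \cite{BT}]\label{finflat}
The map $V$ is finite and flat of degree $p^N$.\hfill$\Box$
\end{thm}

In particular, each $A_\chi$ is an Artinian complete intersection, and hence is Gorenstein.

\begin{thm}[Mochizuki {\cite[Chapter II]{Moc96}}]\label{Moc}
Let $G=\SL_2$. The stack of pairs $(C,\chi)$ with $\chi$ nilpotent is finite and flat over the moduli stack $\mathcal M_g$ of curves. Its open substack of admissible pairs is smooth over $k$. A general curve carries an ordinary oper, and ordinary opers are admissible.\hfill$\Box$
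\end{thm}

\subsection{Differential operators and Frobenius splittings}\label{diff}

We put $X:=T^*M^{(1)}$. The operators $\xi(a)=a^p-a^{[p]}$, for $a$ in the Atiyah algebra of $L$, identify the center of $\cD$ with $\cO_X$. Then $\cD$ is an Azumaya algebra of rank $p^{2N}$ on $X$, and its restriction to the zero section is $\mathcal End(\cE)$ \cite[\S2]{BMR08}.

The Cartier trace $\operatorname{Tr}:\Fr_*\omega_M^{1-p}\to\cO_{M^{(1)}}$ defines a perfect symmetric pairing
$$\langle s,s'\rangle:=\operatorname{Tr}(ss')$$
on $\cE$. A global section of $\omega_M^{1-p}$ is a Frobenius splitting exactly when its trace is $1$ \cite[\S1.3]{BK05}.

We have $\omega_M\otimes L^{-1}=L\otimes\Fr^*\omega_{M^{(1)}}$. Hence the formal adjoint is an anti-involution $u\mapsto u^t$ of $\cD$. It acts by $(-1)^d$ on symbols of order $d$. Since the trace kills exact forms, we have $\langle us,s'\rangle=\langle s,u^ts'\rangle$.

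\section{The Frobenius direct image at the critical level}

\subsection{The center of the vacuum module}

Let $\mathbb V\cong U(z^{-1}\g[z^{-1}])$ be the vacuum module of the affine Lie algebra at the critical level $-h^\vee$. We write $a_n=az^n$ for $a\in\g$. The invariants $\fz:=\mathbb V^{G[\![z]\!]}$ form a commutative algebra. The triangular decomposition of $\g$ gives the Harish-Chandra homomorphism
$$\HC:\fz\longrightarrow U(z^{-1}\ft[z^{-1}])=\cO(\ft^*[\![z]\!]).$$
Here $a_{-n-1}$ is the function that sends $b\in\ft^*[\![z]\!]$ to the coefficient of $z^n$ in $\langle b,a\rangle$. Let $\Op_0$ be the scheme of opers on the formal disc.

\begin{thm}[Feigin--Frenkel, see {\cite[Chapter 8]{Fre07}}]\label{FF}
For $p\ge p_0(G)$ there is a filtered algebra homomorphism $\iota:\cO(\Op_0)\to\fz$ that commutes with changes of coordinate and with $\partial_z$. With a suitable choice of signs, $\HC\circ\iota$ is the pullback along the Miura map $b\mapsto\partial_z+f+b$.
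\end{thm}

\begin{proof}[Remarks on proof]
In characteristic zero, $\iota$ is the Feigin--Frenkel isomorphism. It is determined by $r$ vectors in $\mathbb V$. Each of them lies in a finite-dimensional subspace that is stable under $G[\![z]\!]$ and under changes of coordinate. Hence the statement holds over $\mathbb Z[1/n]$ for some $n$ that depends only on $G$, and we reduce it modulo $p$. For $\SL_2$ the only vector needed is the Segal--Sugawara vector, which is defined over $\mathbb Z[1/2]$. See \cite{DL26} for a systematic treatment in characteristic $p$.
\end{proof}

\begin{lem}\label{HCinj}
The map $\HC$ is injective.
\end{lem}

\begin{proof}
The symbol of $0\ne v\in\fz$ is a non-zero $G[\![z]\!]$-invariant polynomial on $\g^*[\![z]\!]$. Every arc through a regular semisimple element is conjugate into $\ft^*[\![z]\!]$. Hence the restriction of the symbol to $\ft^*[\![z]\!]$ is non-zero. This restriction is the leading term of $\HC(v)$.
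\end{proof}

The elements $\xi(a_n)=a_n^p-(a^{[p]})_{pn}$ are central. Regard $Q_i$ as a polynomial in an $\mathbb F_p$-basis of $\g$, and let $\xi(Q_i)\in\mathbb V$ be obtained by substituting $\xi(a_{-1})$ for each basis element $a$.

\begin{prop}\label{pcenter}
We have $\xi(Q_i)=\iota\big(Q_i(\psi)|_{z=0}\big)$.
\end{prop}

\begin{proof}
The map $\xi$ is equivariant. It kills the central element because the level lies in $\mathbb F_p$, and $\xi(\g[\![z]\!])$ annihilates the vacuum. Hence $\xi(Q_i)\in\fz$, and by Lemma \ref{HCinj} it suffices to compare the images under $\HC$.

The image of $\xi(Q_i)$ is the polynomial $Q_i|_{\ft^*}$ evaluated at the elements $a_{-1}^p-a_{-p}$, where $a$ runs over the simple coroots. The $p$-curvature of $\partial_z+f+b$ lies in a Borel subalgebra, so $Q_i(\psi)$ depends only on its Cartan component. This component pairs with $a$ to give $\langle b,a\rangle^p+\partial_z^{p-1}\langle b,a\rangle$. Its value at $z=0$ is $a_{-1}^p-a_{-p}$, since $(p-1)!=-1$.
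\end{proof}

\subsection{The quantum Hitchin system}

Let $\theta$ be the pinned automorphism of $G$ that induces $-w_0$. It acts on $M$, $L$ and $\cD$.

\begin{prop}\label{QH}
There is a filtered isomorphism $A\cong\Gamma(M,\cD)$ with the following properties:
\begin{enumerate}
\item For $\varphi\in\cO(\cB^{(1)})$, the operator $V^*\varphi\in A$ equals the central element $(h^{(1)})^*\varphi\in\cO(X)$;
\item Both $\theta$ and $u\mapsto u^t$ act on $A$ by the involution $\chi\mapsto\chi^*$.
\end{enumerate}
\end{prop}

\begin{proof}
We follow the construction of \cite[\S\S2--3]{BD}. Fix $x\in C$ and a local coordinate at $x$. The loop group acts on the space of bundles trivialized on the formal disc at $x$, and its central extension acts on $L$. As $\omega_M^{-1}$ has level $2h^\vee$, the level of $L$ is $(p-1)h^\vee$, which is critical in $k$. We obtain a homomorphism $\fz\to\Gamma(M,\cD)$.

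The images of these homomorphisms for different $x$ commute. By the equivariance in Theorem \ref{FF}, the images of the coordinates of $v(0)$ form, as $x$ varies, an oper on $C$ with coefficients in a commutative subalgebra of $\Gamma(M,\cD)$. Its derivatives at $x$ are the images of the derivatives of $v$. This oper defines a filtered map $A\to\Gamma(M,\cD)$ whose associated graded is $h^*$. It is an isomorphism by Proposition \ref{geom} 2).

The algebra $\cO(\cB^{(1)})$ is generated by the values of the components $Q_i$ at points of $C^{(1)}$. The action of $z^{-1}\g[z^{-1}]$ on $L$ comes from a group, and so it respects the $p$-th power operation. Hence the first assertion is the image of Proposition \ref{pcenter}.

The Miura map commutes with diagram automorphisms. By Lemma \ref{HCinj}, so does $\iota$. Thus $\theta$ acts on $A$ by $\chi\mapsto\chi^*$. On $\operatorname{gr}A=\cO(\cB)$ it acts by $(-1)^d$ in degree $d$, just as the formal adjoint does. The two maps are commuting involutions of $A$. Their product is an involution that is trivial on $\operatorname{gr}A$, and hence it is the identity because $p\ne2$.
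\end{proof}

\subsection{The decomposition of $\cE$}\label{sec:dec}

We define
$$\tX:=\Op\times_{\cB^{(1)}}X.$$
By Proposition \ref{QH} 1), right multiplication by $A$ makes $\cD$ a coherent sheaf on $\tX$. Left multiplication makes it a module over the pullback of the Azumaya algebra $\cD$.

\begin{lem}\label{MCM}
The scheme $\tX$ is an integral local complete intersection. The sheaf $\cD$ is maximal Cohen--Macaulay on $\tX$, of generic rank $p^N$.
\end{lem}

\begin{proof}
By Theorem \ref{finflat}, the map $\tX\to X$ is a base change of a finite flat map between smooth varieties. Thus $\tX$ is a local complete intersection, and each of its components dominates $X$, and hence $\Op$. The generic fiber of $\tX\to\Op$ is integral by Proposition \ref{geom} 2). Therefore $\tX$ is irreducible and generically reduced, and so it is integral. The sheaf $\cD$ is locally free of rank $p^{2N}$ over $X$, and $\tX\to X$ has degree $p^N$. The second assertion follows.
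\end{proof}

The center of $\cD$ acts on $\cE$ through the zero section of $X$. By Proposition \ref{QH} 1), the action of $A$ on $\cE$ factors through $\cO(\cN)=\prod_\chi A_\chi$. Let $\cE_\chi$ be the summand that corresponds to $\chi$. It is a vector bundle on $M^{(1)}$.

Let $y$ be a closed point of $M^{(1)}\subset X$, and let $R$ be the local ring of $\tX$ at $(\chi,y)$. Local coordinates of $X$ at $y$ give a system of parameters $\mathbf x$ of $R$. By \S\ref{diff}, we have isomorphisms of $A_\chi$-modules
\begin{equation}\label{fiber}
R/\mathbf xR\cong A_\chi,\qquad \cD_{(\chi,y)}/\mathbf x\cD_{(\chi,y)}\cong\Hom_k(\cE_\chi|_y,\cE|_y),
\end{equation}
where $A_\chi$ acts on the last space through its first argument.

\begin{thm}\label{decomp}
For each $\chi\in\cN$, the bundle $\cE_\chi$ has rank $\dim_kA_\chi$. The Cartier pairing identifies $\cE_\chi^\vee$ with $\cE_{\chi^*}$. Moreover, $\det\cE_\chi$ is trivial.
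\end{thm}

\begin{proof}
For a maximal Cohen--Macaulay $R$-module, the length of the quotient by $\mathbf x$ is the multiplicity with respect to $\mathbf x$. It is therefore the generic rank times the length of $R/\mathbf xR$. As $\cE$ has rank $p^N$, Lemma \ref{MCM} and (\ref{fiber}) give
$$p^N\cdot\operatorname{rank}\cE_\chi=p^N\cdot\dim_kA_\chi.$$

By Proposition \ref{QH} 2), the summands $\cE_\chi$ and $\cE_{\chi'}$ are orthogonal unless $\chi'=\chi^*$. This proves the duality. The same assertion gives $\theta^*\cE_\chi\cong\cE_{\chi^*}$. Since $\theta$ fixes $\omega_M$, it acts trivially on $\Pic M\cong\mathbb Z$. Hence $\det\cE_\chi$ is isomorphic to its own inverse, and so it is trivial.
\end{proof}

\section{Local freeness over regular opers}

The regular opers form an open subset of $\Op$, since $C$ is proper. Let $\tX^{\rm reg}\subset\tX$ be its preimage. We set $\ell:=5|\Delta_+|$, and we choose $c(G)$ such that $g\ge c(G)p$ implies
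\begin{equation}\label{genus}
2g-2>\ell p\qquad\text{and}\qquad g-a(G,\ell)\ge4,
\end{equation}
where $a(G,\ell)$ is the constant in Lemma \ref{codim}. We assume (\ref{genus}) in \S\ref{sec:dV}--\S\ref{sec:split}.

\subsection{The differential of $V$}\label{sec:dV}

\begin{lem}\label{dV}
Let $\chi$ be a regular oper and let $x\in C$. The composition
$$T_\chi\Op\xrightarrow{\ dV\ }\cB^{(1)}\longrightarrow\big(\fc/\fc(-\ell x)\big)^{(1)}$$
is surjective.
\end{lem}

\begin{proof}
We work on the formal disc at $x$. If $\nabla$ varies by $u\in\check\g[\![z]\!]$, then $\psi=\nabla^p$ varies by $\nabla^{p-1}u$, where $\nabla$ acts in the adjoint representation. The covectors $dQ_i(\psi)$ are horizontal because $\psi$ is. Hence the variation of $Q(\psi)$ is
$$\lambda(u):=\Big(\partial_z^{p-1}\big\langle dQ_i(\psi),u\big\rangle\Big)_{1\le i\le r}\in k[\![z^p]\!]^r.$$
As $\psi(0)$ is regular, the map $u\mapsto(\langle dQ_i(\psi),u\rangle)_i$ is onto $k[\![z]\!]^r$. Also $\partial_z^{p-1}$ maps $k[\![z]\!]$ onto $k[\![z^p]\!]$. Thus $\lambda$ is surjective. It is $k[\![z^p]\!]$-linear, and it vanishes on the image of $\nabla$ because $\partial_z^p=0$.

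Next we have
$$\check\g[\![z]\!]=\nabla\check\g[\![z]\!]+\check\g^e[\![z]\!].$$
Indeed, an element of principal degree $j$ has the form $[f,y]+v$ with $v\in\check\g^e[\![z]\!]$ and $y$ of degree $j+1$. The difference $\nabla y-[f,y]$ has degree at least $j+1$, so descending induction on $j$ applies.

Therefore $\lambda$ induces a surjection from $\check\g^e[\![z]\!]/z^{\ell p}$ to $(k[\![z^p]\!]/z^{\ell p})^r$. Finally, $T_\chi\Op=\bigoplus_iH^0(C,\omega_C^{d_i})$ surjects onto $\check\g^e[\![z]\!]/z^{\ell p}$, since $(d_i-1)(2g-2)>\ell p$.
\end{proof}

\subsection{The differential of $h$}

\begin{lem}\label{dh}
There is a closed subset of $T^*M$ of codimension $\ge4$ such that, for every $(P,\phi)$ outside it, the image of $dh$ contains $H^0(C,\fc(-\ell x))$ for some $x\in C$.
\end{lem}

\begin{proof}
By Lemma \ref{codim} and (\ref{genus}), we may assume that $H^0(\ad P(D))=0$ whenever $D$ is effective of degree $\ell$. By Serre duality, the Higgs fields on $P$ then surject onto their jets along every such $D$.

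The non-regular elements of $\g^*$ have codimension three. Hence the fields that are non-regular at two distinct points have codimension at least $6-2=4$ in $T^*_PM$.

A non-zero maximal minor $\delta$ of $dQ$ is a homogeneous polynomial of degree $\sum_i(d_i-1)=|\Delta_+|$. Consider the cone of jets $\phi\in\g^*[z]/z^\ell$ with $\delta(\phi)\equiv0\bmod z^\ell$. Choose $w\in\g^*$ with $\delta(w)\ne0$. The cone meets the linear subspace $w\cdot k[z]/z^\ell$ in codimension five, and so it has codimension at least five. Hence the fields for which all maximal minors vanish to order $\ge\ell$ at some point of $C$ have codimension at least $5-1=4$.

Let $\phi$ avoid both loci, and let $\mathcal I$ be the image of $dQ(\phi):(\ad P)^*\otimes\omega_C\to\fc$. The field $\phi$ is regular away from one point $x$, and $\fc(-\ell x)\subset\mathcal I$ by Cramer's rule. The tangent space of $T^*M$ at $(P,\phi)$ is the first hypercohomology of
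$$\ad P\xrightarrow{\ [\phi,-]\ }(\ad P)^*\otimes\omega_C.$$
Since $C$ is a curve, it surjects onto $H^0(\mathcal K)$, where $\mathcal K$ is the cokernel of this map. The surjection $\mathcal K\to\mathcal I$ is an isomorphism where $\phi$ is regular, so its kernel is torsion. Therefore the image of $dh$ is $H^0(\mathcal I)$.
\end{proof}

\subsection{Splitting along Hitchin fibers}\label{sec:split}

\begin{thm}\label{split}
The scheme $\tX^{\rm reg}$ is regular in codimension three, and $\cD$ is locally free of rank $p^N$ on it. In particular, for each regular oper $\chi$, the module $\cD/\cD\gm_\chi$ splits the Azumaya algebra $\cD$ on the fiber of $h^{(1)}$ over $V(\chi)$.
\end{thm}

\begin{proof}
The scheme $\tX$ is smooth wherever the images of $dV$ and $dh^{(1)}$ span $\cB^{(1)}$. By Lemmas \ref{dV} and \ref{dh}, this holds on $\tX^{\rm reg}$ outside the preimage of a subset of $X$ of codimension $\ge4$. As $\tX\to X$ is finite and flat, the first assertion follows.

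Let $\widehat R$ be the completed local ring of $\tX^{\rm reg}$ at a closed point. It is a complete intersection, and it is regular in codimension three by excellence. By Grothendieck's theorem \cite[XI, Corollaire 3.14]{SGA2}, it is factorial.

An Azumaya algebra of rank $p^{2N}$ over $\widehat R$ is a matrix algebra. Hence the completed stalk of the module $\cD$ is a direct sum of $p^N$ copies of one $\widehat R$-module. By Lemma \ref{MCM}, this module is maximal Cohen--Macaulay of rank one. It is thus reflexive of rank one over a factorial local ring, and so it is free.

The last assertion follows by restriction to $\{\chi\}\times_{\cB^{(1)}}X$.
\end{proof}

\begin{cor}\label{inv}
If $\chi\in\cN$ is admissible, then $\cE_\chi$ is an invertible module over $A_\chi\otimes\cO_{M^{(1)}}$.
\end{cor}

\begin{proof}
By Theorem \ref{split} and (\ref{fiber}), a direct sum of copies of the $k$-dual of $\cE_\chi|_y$ is free over $A_\chi$. Hence this dual is free. As $A_\chi$ is Gorenstein, $\cE_\chi|_y$ is free as well, and its rank is one by Theorem \ref{decomp}. A lift of a generator defines a surjection $A_\chi\otimes\cO\to\cE_\chi$ near $y$. It is an isomorphism because the two vector bundles have the same rank.
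\end{proof}

\subsection{The case $G=\SL_2$}

\begin{prop}\label{sl2}
For $G=\SL_2$, the conclusion of Corollary \ref{inv} holds for all $p\ge3$ and $g\ge4$.
\end{prop}

\begin{proof}
Choose a smooth affine variety $S$, \'etale over $\mathcal M_g$, with a point that represents $C$. Let $M_S\to S$ and $\cN_S\to S$ be the relative versions of $M$ and $\cN$. Let $\cE_S$ be the relative Frobenius direct image of $\omega_{M_S/S}^{(1-p)/2}$.

The Segal--Sugawara operators are defined over $S$, and Proposition \ref{pcenter} is an identity in $\mathbb V$ that does not involve the curve. Hence $\cO(\cN_S)$ acts on $\cE_S$, which becomes a coherent sheaf on $\cN_S\times_SM_S^{(1)}$. This scheme is finite and flat over the smooth variety $M_S^{(1)}$, and $\cE_S$ is a vector bundle on the latter. So $\cE_S$ is maximal Cohen--Macaulay on $\cN_S\times_SM_S^{(1)}$.

Over the admissible locus this scheme is smooth by Theorem \ref{Moc}. The Auslander--Buchsbaum formula shows that $\cE_S$ is locally free there. Restricting to the point $C$, we find that $\cE_\chi$ is locally free over $A_\chi\otimes\cO_{M^{(1)}}$. Its rank is one by Theorem \ref{decomp}.
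\end{proof}

\section{Frobenius splitting of $M$}

We set $\mathcal H_\chi:=H^0(M^{(1)},\cE_\chi)$. This is the generalized eigenspace of $A$ in $H^0(M,L)$ with eigenvalue $\chi$.

\begin{thm}\label{main}
Assume that $\chi\in\cN$ satisfies one of the three hypotheses of Theorem \ref{B}. Then $\mathcal H_\chi$ is a free $A_\chi$-module of rank one, and $\mathcal H_\chi\otimes\cO_{M^{(1)}}\to\cE_\chi$ is an isomorphism.
\end{thm}

\begin{proof}
The sheaf $\cE_\chi$ is invertible over $A_\chi\otimes\cO_{M^{(1)}}$. In the three cases, this follows from Theorem \ref{decomp}, Proposition \ref{sl2} and Corollary \ref{inv}, respectively.

A composition series of $A_\chi$ induces a filtration of $\cE_\chi$ whose graded pieces are all isomorphic to the line bundle $\mathcal L:=\cE_\chi/\gm_\chi\cE_\chi$. A positive power of $\mathcal L$ is $\det\cE_\chi$, which is trivial by Theorem \ref{decomp}. As $\Pic M$ is torsion-free, $\mathcal L$ is trivial. Since $H^1(M,\cO)=0$, it follows that $\cE_\chi$ is a trivial vector bundle. Finally, $H^0(M,\cO)=k$ identifies $\mathcal H_\chi$ with any fiber of $\cE_\chi$, and the fibers are free of rank one over $A_\chi$.
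\end{proof}

\begin{cor}\label{eigen}
In the setting of Theorem \ref{main}, the eigenspace of $A$ in $H^0(M,L)$ with eigenvalue $\chi$ is a line $k\,s_\chi$. The variety $M$ is Frobenius split. We have $\langle s_\chi,s_{\chi^*}\rangle\ne0$ if and only if $\chi$ is ordinary.
\end{cor}

\begin{proof}
The eigenspace is the socle of $\mathcal H_\chi\cong A_\chi$, which is one-dimensional since $A_\chi$ is Gorenstein.

The oper $\chi^*$ satisfies the same hypothesis as $\chi$. By Theorems \ref{decomp} and \ref{main}, the Cartier pairing $\mathcal H_\chi\times\mathcal H_{\chi^*}\to k$ is perfect. If $\langle s,s'\rangle=1$, then $ss'$ is a Frobenius splitting.

By Proposition \ref{QH} 2), the orthogonal complement of $s_{\chi^*}$ in $\mathcal H_\chi$ is $\gm_\chi\mathcal H_\chi$. The socle of $A_\chi$ lies outside its maximal ideal exactly when $A_\chi=k$.
\end{proof}

\begin{cor}\label{exist}
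Assume that $G=\SL_2$ or $g\ge c(G)p$. If $C$ carries an admissible nilpotent $\mathrm{PGL}_2$-oper, then it carries an admissible nilpotent $\check G$-oper, and Corollary \ref{eigen} applies. This is the case for a general curve $C$.
\end{cor}

\begin{proof}
The principal homomorphism $\mathrm{PGL}_2\to\check G$ takes opers to opers, commutes with $p$-curvature, and takes non-zero nilpotent elements to regular nilpotent elements. The last assertion is part of Theorem \ref{Moc}.
\end{proof}

{\footnotesize
\begin{thebibliography}{99}
\bibitem{And80} H. H. Andersen, The Frobenius morphism on the cohomology of homogeneous vector bundles on $G/B$, Ann. of Math. 112 (1980).
\bibitem{BD} A. Beilinson and V. Drinfeld, Quantization of Hitchin's integrable system and Hecke eigensheaves, preprint.
\bibitem{BB07} R. Bezrukavnikov and A. Braverman, Geometric Langlands correspondence for $\mathcal D$-modules in prime characteristic: the $\mathrm{GL}(n)$ case, Pure Appl. Math. Q. 3 (2007).
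\bibitem{BMR08} R. Bezrukavnikov, I. Mirkovi\'c and D. Rumynin, Localization of modules for a semisimple Lie algebra in prime characteristic, Ann. of Math. 167 (2008).
\bibitem{BT} R. Bezrukavnikov and R. Travkin, Quantization of Hitchin integrable system via positive characteristic, with an appendix by R. Bezrukavnikov, T.-H. Chen and X. Zhu, arXiv:1603.01327.
\bibitem{BH10} I. Biswas and N. Hoffmann, The line bundles on moduli stacks of principal bundles on a curve, Doc. Math. 15 (2010).
\bibitem{BH12} I. Biswas and N. Hoffmann, Poincar\'e families of $G$-bundles on a curve, Math. Ann. 352 (2012).
\bibitem{BK05} M. Brion and S. Kumar, Frobenius splitting methods in geometry and representation theory, Birkh\"auser, 2005.
\bibitem{CZ17} T.-H. Chen and X. Zhu, Geometric Langlands in prime characteristic, Compos. Math. 153 (2017).
\bibitem{DL26} G. Dhillon and I. Losev, Affine Harish-Chandra center in positive characteristic, arXiv:2609.23560.
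\bibitem{Dia97} F. Diamond, The Taylor--Wiles construction and multiplicity one, Invent. Math. 128 (1997).
\bibitem{EFK} P. Etingof, E. Frenkel and D. Kazhdan, An analytic version of the Langlands correspondence for complex curves, arXiv:1908.09677.
\bibitem{Fal03} G. Faltings, Algebraic loop groups and moduli spaces of bundles, J. Eur. Math. Soc. 5 (2003).
\bibitem{Fre07} E. Frenkel, Langlands correspondence for loop groups, Cambridge University Press, 2007.
\bibitem{Gro16} M. Groechenig, Moduli of flat connections in positive characteristic, Math. Res. Lett. 23 (2016).
\bibitem{SGA2} A. Grothendieck, Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux (SGA 2).
\bibitem{Hab80} W. J. Haboush, A short proof of the Kempf vanishing theorem, Invent. Math. 56 (1980).
\bibitem{IMP} S. Ilangovan, V. B. Mehta and A. J. Parameswaran, Semistability and semisimplicity in representations of low height in positive characteristic, in: A tribute to C. S. Seshadri, Birkh\"auser, 2003.
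\bibitem{Kat21} S. Kato, Frobenius splitting of Schubert varieties of semi-infinite flag manifolds, Forum Math. Pi 9 (2021), e5.
\bibitem{MR96} V. B. Mehta and T. R. Ramadas, Moduli of vector bundles, Frobenius splitting, and invariant theory, Ann. of Math. 144 (1996).
\bibitem{Moc96} S. Mochizuki, A theory of ordinary $p$-adic curves, Publ. RIMS 32 (1996), 957--1151.
\bibitem{Ngo10} B. C. Ng\^o, Le lemme fondamental pour les alg\`ebres de Lie, Publ. Math. IH\'ES 111 (2010).
\bibitem{SZ} X. Sun and M. Zhou, Frobenius splitting of moduli spaces of parabolic bundles, preprint, 2023.
\end{thebibliography}}

\end{document}
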